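\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks]{hyperref}
\usepackage{enumitem}

\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.2em,label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
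\newcommand{\fm}{\mathfrak m}
\newcommand{\vG}{{}^{\vee}G}
\newcommand{\vK}{{}^{\vee}K}
\newcommand{\vL}{{}^{\vee}L}
\newcommand{\vP}{{}^{\vee}P}
\newcommand{\vfg}{{}^{\vee}\fg}
\newcommand{\vfk}{{}^{\vee}\fk}
\newcommand{\vfs}{{}^{\vee}\fs}
\newcommand{\vfp}{{}^{\vee}\mathfrak p}
\newcommand{\vfu}{{}^{\vee}\mathfrak u}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\mic}{\mathrm{mic}}
\newcommand{\pr}{\mathrm{pr}}

\title[Multiplicities in real Arthur packets]
{Failure of Multiplicity One for Real Arthur Packets,\\
and Semisimplicity on Slodowy Slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adams, Barbasch and Vogan attach a representation of a finite component
group to each member of a real Arthur packet. We show that it can be
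reducible: multiplicity one fails for the split groups of types $F_4$ and
$E_8$. The extra multiplicity is forced by the monodromy of a microlocal
local system around a boundary orbit of an associated variety. We also
prove a general theorem about boundary orbits. For a real reductive
algebraic group, the reduction of any irreducible Harish-Chandra module to
the finite $W$-algebra at any point of its associated variety is
semisimple.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\RR$ with $L$-group
$\vG^\Gamma$, let $\psi\colon W_\RR\times SL_2(\CC)\to\vG^\Gamma$ be an
Arthur parameter, and let $A_\psi$ be the component group of its
centralizer. To each irreducible representation $\pi$ of a strong real
form of $G$, Adams--Barbasch--Vogan \cite{ABV92} attach a
finite-dimensional representation $\chi^\mic_\psi(\pi)$ of $A_\psi$, or in
general of a central extension of $A_\psi$. The Arthur packet and its
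stable virtual character are
\[
 \Pi_\psi=\{\pi:\chi^\mic_\psi(\pi)\neq0\},
 \qquad
 \eta_\psi=\sum_{\pi\in\Pi_\psi}\pm\dim\chi^\mic_\psi(\pi)\,\pi .
\]
The packet is \emph{multiplicity free} if $\chi^\mic_\psi(\pi)$ is
irreducible for every member $\pi$.

Adams--Ionov--Mason-Brown--Vogan \cite{AIMV26} show that $\Pi_\psi$
consists of unitary representations and is contained in the support of a
family induced from a unipotent packet. Yang \cite{Yan26} shows that this
containment is an equality. These results leave open whether the packets
are multiplicity free. Multiplicity one is known for Adams--Johnson packets
\cite{AJ87}, for Arthur's packets of complex classical and real unitary
groups \cite{MR17,MR19}, and for Arthur's packets of $p$-adic classical
groups \cite{Moe11}. We prove that it does not extend to all real groups.

Let $G$ be split of type $F_4$ or $E_8$. Let
$\varphi_1\colon SL_2(\CC)\to\vG$ be a long root homomorphism, let $J$ be
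its centralizer, and let $\varphi_0\colon SL_2(\CC)\to J$ correspond to
the distinguished orbit in the third column below. Write $(e_i,h_i,f_i)$
for the triple of $\varphi_i$, and $(e,h,f)$ for the sum of the two
triples.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c|c|c|c}
 \vG & J & e_0 & e & \dim\vG e_0 & \dim\vG e & Z_{\vG}(e,h,f)
   & Z_J(\varphi_0)\\ \hline
 F_4 & Sp_6 & C_3(a_1) & F_4(a_3) & 38 & 40 & S_4 & S_2\times S_2\\
 E_8 & E_7^{\mathrm{sc}} & E_7(a_5) & E_8(a_7) & 206 & 208 & S_5
   & S_2\times S_3
\end{array}
\end{equation}
These data are taken from \cite[Chapters~6 and~8]{CM93} and the tables of
\cite{Som98}. Define $\iota\colon W_\RR\to SL_2(\CC)$ by
$\iota(z)=\diag(z/|z|,|z|/z)$ for $z\in\CC^\times$ and
$\iota(j)=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
Suppressing the Galois factor of $\vG^\Gamma=\vG\times\Gamma$, put
\[
 \psi_+(w,g)=\varphi_1(g)\varphi_0(g),
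 \qquad
 \psi_-(w,g)=\varphi_1(\iota(w))\varphi_0(g),
 \qquad
 t=\varphi_1(-1)\in A_{\psi_+}.
\]
Both parameters have infinitesimal character $h/2$. The first is unipotent
and the second is not.

\begin{theorem}\label{thm:main}
Let $G$ be split of type $F_4$ or $E_8$.
\begin{enumerate}
\item Every irreducible representation of $A_{\psi_+}$ occurs in
$\chi^\mic_{\psi_+}(\pi)$ for some $\pi\in\Pi_{\psi_+}$.
\item For every $\pi$, one has
$\dim\chi^\mic_{\psi_-}(\pi)\geq\dim\chi^\mic_{\psi_+}(\pi)^{t=-1}$.
\item There is an irreducible representation $\pi$ of the split group
$G(\RR)$ for which $\chi^\mic_{\psi_-}(\pi)$ is reducible. Thus
$\Pi_{\psi_-}$ is not multiplicity free.
\end{enumerate}
\end{theorem}

The element $e_0$ lies in the boundary of the orbit of $e$, and the example
comes from the behavior of a simple perverse sheaf along the Slodowy slice
at $e_0$. Our second result concerns such slices in general. It applies
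both to the original group and to the dual group.

Now let $G$ be any connected complex reductive group, let $\theta$ be an
involution of $G$ with eigenspace decomposition $\fg=\fk\oplus\fs$, and let
$K$ be an open subgroup of $G^\theta$. Identify $\fg^*$ with $\fg$ by a
nondegenerate symmetric form $B$ invariant under $G$ and $\theta$. Let
$(e,h,f)$ be any $\mathfrak{sl}_2$-triple with $e,f\in\fs$ and $h\in\fk$,
and let $\fg(i)$ be the $i$-eigenspace of $\operatorname{ad}h$. Put
\[
 \fm=(\fk\cap\fg(-1))\oplus\bigoplus_{i\leq-2}\fg(i),
 \qquad
 \xi=B(e,\cdot)|_\fm,
 \qquad
 d=\dim(\fm\cap\fs).
\]
The finite $W$-algebra of $e$ is $\cW=\End_\fg(Q)^{\mathrm{op}}$, where
$Q=U(\fg)\otimes_{U(\fm)}\CC_\xi$. For every $\fg$-module $V$, it acts on
$\Ext^i_\fg(Q,V)=H^i(\fm,V\otimes\CC_{-\xi})$. Put
$\Wh_e(V)=H^d(\fm,V\otimes\CC_{-\xi})$.

\begin{theorem}\label{thm:semisimple}
Let $V$ be an irreducible $(\fg,K)$-module. Then
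$H^i(\fm,V\otimes\CC_{-\xi})=0$ for $i\neq d$, and $\Wh_e(V)$ is a finite
direct sum of simple $\cW$-modules. It is nonzero if and only if $e$
belongs to the associated variety of $V$.
\end{theorem}

Restriction to $W$-algebras was developed by Losev and Ginzburg for
bimodules \cite{Los11,Gin09}, and by Losev and Losev--Yu for
$(\fg,K)$-modules \cite[Section~6.1]{Los15}, \cite[Section~5]{LY23}. We
use the cohomological definition above and do not need a comparison with
their functors. When $e$ lies in an open orbit of the associated variety,
the restriction is finite dimensional, and its semisimplicity goes back to
\cite{Los11}. The new assertion in Theorem~\ref{thm:semisimple} is
semisimplicity at all boundary points, with no hypothesis on their
codimension or on the infinitesimal character.

For Theorem~\ref{thm:main}, we construct a smooth projective variety over
the parameter space on which the Arthur covector of $\psi_+$ has finitely
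many critical points, including a free $A_{\psi_+}$-orbit. This gives (i).
We then show that the conormal varieties of $\psi_+$ and $\psi_-$ cross
normally along a divisor, with local monodromy $t$. This gives (ii). For
Theorem~\ref{thm:semisimple}, a filtration argument shows that Whittaker
averaging preserves coherence of $\cD$-modules on $K\backslash G$. A
theorem of Gaitsgory then exhibits this non-proper direct image as a
summand of a proper one, and the decomposition theorem applies.

The two proofs are independent. Theorem~\ref{thm:main} gives only a lower
bound for the multiplicity, and we do not classify the packets for which
multiplicity one fails. Barbasch--Trapa \cite{BT10} showed that boundary
orbits in a special piece give stable combinations of special unipotent
representations, and their examples include the orbits in
\eqref{eq:table}. The corresponding $p$-adic packets for $F_4$ were
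proposed in \cite{CMO22} and computed in \cite{BL25}. The comparison of
$!$- and $*$-Whittaker averaging originates in \cite{BBM04}; see
\cite{DF24} for generalized Whittaker averaging on flag varieties.

\section{Background on Arthur packets}\label{sec:background}

In Sections~\ref{sec:background}--\ref{sec:divisor}, the notation is that
of Theorem~\ref{thm:main}.

\subsection{The flag-variety model}

Put $\lambda=h/2$ and let $\vfg_n$ be the $n$-eigenspace of
$\operatorname{ad}\lambda$. Since $e$ is distinguished, these eigenvalues
are integers. Let $\vP$ be the parabolic with Lie algebra
$\bigoplus_{n\geq0}\vfg_n$, and let $\vL=Z_{\vG}(\lambda)$. Put
\[
 y=\exp(\pi i\lambda),\qquad \vK=Z_{\vG}(y),\qquad
 X=\vG/\vP,\qquad x=1\vP,\qquad Z=\vK x.
\]
Write $\vfg=\vfk\oplus\vfs$ for the eigenspace decomposition of $\Ad(y)$.
Then $e_i,f_i\in\vfs$ and $h_i\in\vfk$. The orbit $Z$ is closed because
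$y$ normalizes $\vP$.

For a point $z$ of a partial flag variety of $\vG$, let $\vfp_z$ be its
parabolic subalgebra and $\vfu_z$ the nilradical. The Killing form
identifies the cotangent space at $z$ with $\vfu_z$. If
$m\colon T^*X\to\vfg$ is the moment map, then $m^{-1}(\vfs)$ is the union
of the conormal bundles of the $\vK$-orbits. Since $\vP$ is the
Jacobson--Morozov parabolic of the even element $e$,
\begin{equation}\label{eq:birational}
 m^{-1}(e)=\{(x,e)\}.
\end{equation}

The group $\vG$ is simply connected and $y^2=1$. The block of the ABV space
determined by $\lambda$ and $y$ is therefore $\vG\times^{\vK}X$. Each
simple $\vK$-equivariant perverse sheaf $P$ on $X$ corresponds to an
irreducible representation $\pi(P)$ of a strong real form of $G$.

Suppose that an Arthur parameter $\psi$ has geometric parameter
$(y,x_\psi)$ in this block, and let $e_\psi$ be the nilpositive element of
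its Arthur triple. Then $(x_\psi,e_\psi)$ is a regular conormal vector to
$\vK x_\psi$. The members of $\Pi_\psi$ are among the $\pi(P)$, and
$\chi^\mic_\psi(\pi(P))$ is the normal Morse group of $P$ at this covector.
This group is an exact functor of $P$. Its dimension is the multiplicity of
$\overline{T^*_{\vK x_\psi}X}$ in the characteristic cycle of $P$. See
\cite[Proposition~22.9 and Theorem~24.8]{ABV92},
\cite[Propositions~3.7.1 and~3.7.3]{AIMV26}, and
\cite[Lemma~2.2]{Yan26}.

\subsection{The two parameters}

Put $A=A_{\psi_+}=Z_{\vG}(e,h,f)$. This is the stabilizer of $e$ in $\vL$.
The Arthur covector of $\psi_+$ is $(x,e)$.

We have $e_0,e_1\in\vfg_1$ and $f_1\in\vfg_{-1}$. Hence the stabilizer of
$x$ in $\varphi_1(SL_2(\CC))$ is the upper triangular subgroup, and the
orbit of $x$ is a curve $\PP^1\subset X$. Let $T_1\subset\vK$ be the image
of the diagonal torus under $\varphi_1$. It has two fixed points $x,x_\infty$
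on this curve and is transitive on their complement.

\begin{lemma}\label{lem:parameters}
The element $t$ is a transposition in $A$, and
$A_{\psi_-}=Z_A(t)=Z_J(\varphi_0)$. A conjugate of $\psi_-$ has geometric
parameter $(y,x')$ and Arthur covector $(x',e_0)$, where
$x'\in\PP^1\setminus\{x,x_\infty\}$.
\end{lemma}

\begin{proof}
The centralizer of the involution $t$ is $J\cdot\varphi_1(SL_2(\CC))$, and
$t\in J$. Since $t=\psi_-(-1,1)$, the centralizer of $\psi_-$ lies in this
group. An element $c\varphi_1(g)$, with $c\in J$, centralizes $\psi_-$
exactly when $c$ centralizes $\varphi_0$ and $g=\pm1$, because $\iota$ is
irreducible. The same condition says that it centralizes $(e,h,f)$. This
proves the equalities of groups. By \eqref{eq:table}, $Z_A(t)$ has order
$4$ or $12$. A double transposition in $S_4$ or $S_5$ has centralizer of
order $8$, so $t$ is a transposition.

The first coordinate of the geometric parameter of $\psi_-$ is
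\[
 \exp(\pi i\lambda)\psi_-(j,1)
 =\exp(\pi ih_0/2)\,\varphi_1(n),
 \qquad n=\diag(i,-i)\,\iota(j).
\]
The matrix $n$ is antidiagonal, so $gng^{-1}=\diag(i,-i)$ for some
$g\in SL_2(\CC)$. Conjugating $\psi_-$ by $\varphi_1(g)$ leaves $\varphi_0$
unchanged and gives the geometric parameter $(y,x')$, where
$x'=\varphi_1(g)x$. Since $\varphi_1(n)$ does not fix $x$, the element
$\varphi_1(\diag(i,-i))\in T_1$ does not fix $x'$.
\end{proof}

\section{Realization of component-group representations}

Number the simple roots as in Bourbaki, with $\lambda$ dominant. Then $\vP$
is the maximal parabolic obtained by deleting $\alpha_2$ in type $F_4$, and
$\alpha_5$ in type $E_8$. Let $\vP'$ be the standard parabolic obtained by
deleting $\alpha_3$ in type $F_4$, and $\alpha_3,\alpha_8$ in type $E_8$.
Its Levi factor has type $A_2+\widetilde A_1$ or $A_5+A_1$. Thus
$X'=\vG/\vP'$ has dimension $20$ or $104$, and in both cases
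$2\dim X'=\dim\vG e$. Let $\cI\subset X\times X'$ be the closed
$\vG$-orbit, and put
\[
 \Omega=\{z\in X':(x,z)\in\cI,\ e\in\vfu_z\}.
\]

\begin{lemma}\label{lem:faithful}
The set $\Omega$ is finite, and $A$ acts faithfully on it.
\end{lemma}

\begin{proof}
The moment map $T^*X'\to\vfg$ is equivariant, and its source has dimension
$\dim\vG e$. Its fiber over $e$ is therefore finite, and so is $\Omega$.

Let $\vfu'$ be the nilradical of the Lie algebra of $\vP'$. The fiber of
$\cI$ over $x$ is $\vL/(\vL\cap\vP')$. The coset of $l\in\vL$ belongs to
$\Omega$ exactly when $\Ad(l)^{-1}e$ has zero image in
$\vfg_1/(\vfg_1\cap\vfu')$. The element $e$ lies in the open $\vL$-orbit of
$\vfg_1$. We use the classical description of these two prehomogeneous
spaces and their generic stabilizers \cite{WY92}.

In type $F_4$, the space $\vfg_1$ consists of pairs of ternary quadratic
forms. The pair $e$ has four common zeros in $\PP^2$, and $A=S_4$ is their
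permutation group. The quotient $\vfg_1/(\vfg_1\cap\vfu')$ has weights
$\alpha_2$ and $\alpha_1+\alpha_2$. The quotient map evaluates both forms
at the point of $\PP^2$ fixed by $\vL\cap\vP'$. Hence $\Omega$ is the set
of the four common zeros.

In type $E_8$, the space $\vfg_1$ consists of linear maps
$\CC^4\to\bigwedge^2(\CC^5)^*$. The map $e$ has value of rank two at exactly
five points of $\PP^3$. They are in general position, and $A=S_5$ is their
permutation group. The quotient $\vfg_1/(\vfg_1\cap\vfu')$ has dimension
nine. It is $\Hom(E_1,\bigwedge^2E_2^*)$, where $E_1\subset\CC^4$ and
$E_2\subset\CC^5$ are the three-dimensional subspaces stable under
$\vL\cap\vP'$. Hence $\Omega$ is the set of pairs $(E_1,E_2)$ of
three-dimensional subspaces such that every form in $e(E_1)$ vanishes on
$E_2$.

Let $E_1$ be spanned by three of the five points. Then $e(E_1)$ is spanned
by three forms $a_i\wedge b_i$, which define three lines in
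$\PP((\CC^5)^*)$. Any three lines in $\PP^4$ meet a common line, and its
annihilator $E_2\subset\CC^5$ is isotropic for all three forms. Thus each
of the ten planes through three of the five points occurs as the first
coordinate of a point of $\Omega$. The group $S_5$ permutes these planes
faithfully.
\end{proof}

\begin{proposition}\label{prop:realization}
Every irreducible representation of $A$ occurs in
$\chi^\mic_{\psi_+}(\pi(P))$ for some simple $\vK$-equivariant perverse
sheaf $P$ on $X$.
\end{proposition}

\begin{proof}
Put $k=|\Omega|$. Let $Y$ be the variety of chains
\[
 (x_0,z_1,x_1,\dots,z_k,x_k),
 \qquad x_0\in Z,\quad (x_{i-1},z_i)\in\cI,\quad (x_i,z_i)\in\cI,
\]
and let $p\colon Y\to X$ send a chain to $x_k$. The variety $Y$ is an
iterated bundle of flag varieties over $Z$. It is smooth and projective,
and $p$ is $\vK$-equivariant.

We first find the chains $c\in p^{-1}(x)$ at which the covector $e$
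annihilates the image of $dp_c$. One may move the whole chain by $\vK$. One
may also move the part following a given vertex by the stabilizer of that
vertex. This stabilizer is transitive on the possible choices of the next
vertex, so these motions span $T_cY$. The image of $dp_c$ is therefore the
image in $\vfg/\vfp_x$ of
\[
 \vfk+\sum_i\vfp_{x_i}+\sum_i\vfp_{z_i}.
\]
The element $e$ is orthogonal to $\vfk$. It annihilates the displayed space
exactly when it lies in every $\vfu_{x_i}$ and every $\vfu_{z_i}$. By
\eqref{eq:birational}, this means that $x_i=x$ and $z_i\in\Omega$ for all
$i$. These chains form the $A$-set $\Omega^k$.

Choose a small $A$-stable normal slice $N$ to $Z$ at $x$, and an
$A$-invariant holomorphic function $\ell$ on $N$ with $\ell(x)=0$ and
$d\ell_x=e$. Since $p$ is equivariant, $p^{-1}(N)$ is smooth. For
$c\in p^{-1}(x)$, we have $T_cY=T_cp^{-1}(N)+\vfk\cdot c$. Hence the critical
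points of $\ell\circ p$ in $p^{-1}(x)$ are the points of $\Omega^k$. Any
other critical point would map to a critical point of $\ell$ on a stratum
of $N\setminus\{x\}$. There are none when $N$ is small, because $(x,e)$ is
regular.

Up to a shift, the normal Morse complex of $Rp_*\CC_Y$ at $(x,e)$ is the
stalk of vanishing cycles $\phi_\ell(Rp_*\CC_Y|_N)_x$. Vanishing cycles
commute with proper direct image, so this stalk is
\[
 \bigoplus_{c\in\Omega^k}\bigl(\phi_{\ell\circ p}\CC\bigr)_c .
\]
Each summand is nonzero, since an isolated critical point has positive
Milnor number. The group $A$ permutes the summands. By
Lemma~\ref{lem:faithful}, a tuple listing all elements of $\Omega$ has
trivial stabilizer. The cohomology of the Morse complex therefore contains
the regular representation of $A$.

This cohomology is the sum of the Morse groups of the perverse cohomology
sheaves of $Rp_*\CC_Y$; see \cite[Lemma~3.2]{Yan26}. By exactness, each
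irreducible representation of $A$ occurs in the Morse group of one of their
simple constituents.
\end{proof}

\section{Passage through a boundary divisor}\label{sec:divisor}

Put $\Lambda_+=T^*_ZX$ and $\Lambda_-=\overline{T^*_{\vK x'}X}$, with $x'$
as in Lemma~\ref{lem:parameters}. Let $\nu_0=(x,e_0)$.

\begin{lemma}\label{lem:node}
Near $\nu_0$, the set $m^{-1}(\vfs)$ is $\Lambda_+\cup\Lambda_-$. Both
components are smooth there, and their scheme-theoretic intersection $D$ is
a smooth divisor in each. The curve $s\mapsto(x,e_0+se_1)$ lies in
$\Lambda_+$ and meets $D$ transversely at $s=0$.
\end{lemma}

\begin{proof}
Let $S_0=e_0+\vfg^{f_0}$ be the Slodowy slice at $e_0$. The map
$\vG\times S_0\to\vfg$ is smooth and $m$ is equivariant. Hence
$m^{-1}(S_0)$ is smooth of pure dimension $2\dim X-\dim\vG e_0=2$. Consider
\[
 E=\{\varphi_1(g)\cdot(x,e_0+se_1):g\in SL_2(\CC),\ s\in\CC\}\subset T^*X.
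\]
It is a closed bundle of affine lines in $T^*X|_{\PP^1}$. It lies in
$m^{-1}(S_0)$ because $\varphi_1$ commutes with $\varphi_0$. Having
dimension two, it is a connected component of $m^{-1}(S_0)$.

The Lie algebra of $\varphi_1(SL_2(\CC))$ meets $\vfs$ in
$\CC e_1+\CC f_1$, whose nilpotent elements are $\CC e_1\cup\CC f_1$.
Therefore $E\cap m^{-1}(\vfs)$ is the union of the section
$\PP^1\times\{e_0\}$ and the fibers over $x$ and $x_\infty$. Near $\nu_0$
it consists of two smooth curves meeting transversely in $E$.

We have $\vfs=[\vfk,e_0]\oplus\vfs^{f_0}$. Choose a small submanifold
$K_1\subset\vK$ through $1$ whose tangent space is complementary to
$\vfk^{e_0}$. The action map $K_1\times(S_0\cap\vfs)\to\vfs$ is then a local
isomorphism at $(1,e_0)$. Its base change
\[
 K_1\times m^{-1}(S_0\cap\vfs)\longrightarrow m^{-1}(\vfs)
\]
is a local isomorphism at $(1,\nu_0)$. Thus the reduced space
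$m^{-1}(\vfs)$ is locally the product of a manifold and an ordinary node.

It remains to identify the two branches. The points $(x,e_0+se_1)$ with
$s\neq0$ form the $T_1$-orbit of the regular covector $(x,e)$, so their
branch lies in $\Lambda_+$. The points $(z,e_0)$ with
$z\in\PP^1\setminus\{x,x_\infty\}$ form the $T_1$-orbit of the regular
covector $(x',e_0)$, so their branch lies in $\Lambda_-$. These components
are distinct, since their dense orbits have different images under $m$.
\end{proof}

We use two standard facts about the microlocalization $\mu_ZP$ of a
perverse sheaf $P$. Up to a shift it is a perverse sheaf on $\Lambda_+$,
and its stalks at regular covectors are the normal Morse groups of $P$
\cite[Section~10.3]{KS90}. Its characteristic cycle is the specialization
of the characteristic cycle of $P$ to the normal bundle of $\Lambda_+$ in
$T^*X$, identified with $T^*\Lambda_+$ by the symplectic form
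\cite[Section~7]{Gin86}.

\begin{proposition}\label{prop:inequality}
For every simple $\vK$-equivariant perverse sheaf $P$ on $X$,
\[
 \dim\chi^\mic_{\psi_-}(\pi(P))\geq
 \dim\chi^\mic_{\psi_+}(\pi(P))^{t=-1}.
\]
\end{proposition}

\begin{proof}
Put $n_\pm=\dim\chi^\mic_{\psi_\pm}(\pi(P))$. By Lemmas~\ref{lem:parameters}
and~\ref{lem:node}, the characteristic cycle of $P$ near $\nu_0$ is
$n_+[\Lambda_+]+n_-[\Lambda_-]$. The first component specializes to the
zero section of $T^*\Lambda_+$. The second specializes, with multiplicity
one, to the normal line bundle of $D$ in $\Lambda_-$, which is
$T^*_D\Lambda_+$.

Restrict $\mu_ZP$ to a small disc in the curve $s\mapsto(x,e_0+se_1)$. This
restriction is noncharacteristic. Up to a shift, it is a perverse sheaf
with generic stalk $\chi^\mic_{\psi_+}(\pi(P))$ and with vanishing cycles
of dimension $n_-$ at $s=0$. If $T$ is its monodromy, then $T-1$ is the
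composite of the canonical map and the variation. It factors through the
vanishing cycles, so $\operatorname{rank}(T-1)\leq n_-$.

The sheaf $\mu_ZP$ is $\vK$-equivariant, and $\varphi_1(\diag(u,u^{-1}))$
acts on the curve by $s\mapsto u^2s$. A loop around $s=0$ lifts to a path
in $T_1$ from $1$ to $t$. Hence $T$ is the action of the involution $t$,
and the rank of $T-1$ is the dimension of its $(-1)$-eigenspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (i) and (ii) are Propositions~\ref{prop:realization}
and~\ref{prop:inequality}; the right side of (ii) vanishes unless $\pi$ is
one of the $\pi(P)$.

For (iii), let $\rho$ be the exterior square of the reflection
representation of $A$. It is irreducible. By Lemma~\ref{lem:parameters},
$t$ is a reflection, so $\rho^{t=-1}$ has dimension $2$ for $S_4$ and $3$
for $S_5$. By (i), choose $\pi$ such that $\chi^\mic_{\psi_+}(\pi)$
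contains $\rho$. By (ii), the dimension of $\chi^\mic_{\psi_-}(\pi)$ is at
least $2$ in type $F_4$ and at least $3$ in type $E_8$. The irreducible
representations of $A_{\psi_-}$ have dimension $1$ in the first case and at
most $2$ in the second. Thus $\chi^\mic_{\psi_-}(\pi)$ is reducible.

Finally, $\pi\in\Pi_{\psi_+}$ is special unipotent
\cite[Corollary~27.13]{ABV92}. The orbits $F_4(a_3)$ and $E_8(a_7)$ are
self-dual, so the annihilator of $\pi$ is attached to the orbit with the
same label. This orbit must meet the Lie algebra of the real form that
carries $\pi$. Its weighted Dynkin diagram therefore vanishes at the black
nodes of the Satake diagram. The nodes $\alpha_2$ of $F_4$ and $\alpha_5$
of $E_8$ have weight $2$ and are black for every nonsplit form. Hence the
real form is split.
\end{proof}

\section{Whittaker cohomology of Harish-Chandra modules}

From now on, the notation is that of Theorem~\ref{thm:semisimple}. An
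irreducible $(\fg,K)$-module is a finite direct sum of irreducible
$(\fg,K^\circ)$-modules, so we assume that $K$ is connected. Write
$U=U(\fg)$.

\subsection{The Kazhdan filtration}

The subspaces $\fk\cap\fg(-1)$ and $\fs\cap\fg(-1)$ are complementary in
$\fg(-1)$, and both are isotropic for the symplectic form
$B(e,[\cdot,\cdot])$. They are therefore Lagrangian, and $\fm$ is one of
the subalgebras used to define $\cW$ in \cite{GG02}. Put
\[
 \fm_\fk=\fm\cap\fk,\quad \fm_\fs=\fm\cap\fs,\quad
 M=\exp\fm,\quad M_K=\exp\fm_\fk,\quad
 \fm_\xi=\{a-\xi(a):a\in\fm\}.
\]
The character $\xi$ vanishes on $\fm_\fk$. Let $S=e+\fg^f$ and
$S_\fs=S\cap\fs$. The Kazhdan filtration of $U$ assigns degree $i+2$ to
$\fg(i)$.

We recall three facts from \cite[Lemma~2.1, Theorems~4.1 and~6.1]{GG02}.
The action map $M\times S\to e+\fm^\perp$ is an isomorphism. The algebra
$\gr\cW$ is $\CC[e+\fm^\perp]^M=\CC[S]$. Finally, by Skryabin's theorem,
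$\Hom_\fg(Q,\cdot)$ is an equivalence from the category of $\fg$-modules on
which $\fm_\xi$ acts locally nilpotently to the category of $\cW$-modules,
with inverse $Q\otimes_\cW(\cdot)$.

Taking fixed points of $(\theta,-\theta)$ in the first isomorphism gives
\begin{equation}\label{eq:slice}
 M_K\times S_\fs\xrightarrow{\ \sim\ }\Sigma:=e+(\fm^\perp\cap\fs).
\end{equation}
For $v\in S_\fs$, the equality $\fg=[\fg,v]+\fg^f$ gives
$\fs=[\fk,v]+\fs^f$. Hence the action map $K\times\Sigma\to\fs$ is smooth.

The next lemma adapts the filtration method of \cite{GG02,Gin09}.

\begin{lemma}\label{lem:filtration}
Let $N$ be a finitely generated $(\fg,K)$-module with a $K$-stable good
filtration $N_p$, and regard $\gr N$ as a coherent sheaf on $\fs$. Then
$H^i(\fm,N\otimes\CC_{-\xi})=0$ for $i\neq d$. The $\cW$-module $\Wh_e(N)$
has an exhaustive filtration, bounded below, with associated graded module
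$(\gr N)|_{S_\fs}$. In particular, it is finitely generated, and it is
nonzero exactly when $e\in\operatorname{Supp}(\gr N)$.
\end{lemma}

\begin{proof}
Filter $N$ by assigning degree $2p+i$ to the $i$-eigenspace of $h$ in
$N_p$. Assign degree $-i-2$ to the dual of $\fm\cap\fg(i)$. This filters
the cochain complex $C(N)=\bigwedge\fm^*\otimes N\otimes\CC_{-\xi}$. We
compute its spectral sequence and then prove convergence.

Since $\fk$ acts by zero on $\gr N$, the differential of $\gr C(N)$ is the
Koszul differential of the functions $a-\xi(a)$ for $a\in\fm_\fs$. These
functions cut out $\Sigma$ in $\fs$. The sheaf $\gr N$ is $K$-equivariant
and $K\times\Sigma\to\fs$ is flat, so the derived restriction of $\gr N$ to
$\Sigma$ is concentrated in degree zero. Thus
\[
 E_1=\textstyle\bigwedge^d\fm_\fs^*\otimes\bigwedge\fm_\fk^*\otimes
 (\gr N)|_\Sigma .
\]
Every class in $E_1$ is represented in
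$\bigwedge^d\fm_\fs^*\otimes\bigwedge\fm_\fk^*\otimes N$. This is a
subcomplex of $C(N)$, and its differential is the cochain differential of
$\fm_\fk$. That differential lowers the filtration by two, because $\fk$
preserves each $N_p$. It follows that $d_1=0$, and that $d_2$ computes the
cohomology of $\fm_\fk$ with coefficients in $(\gr N)|_\Sigma$. By
\eqref{eq:slice}, this module is $\CC[M_K]\otimes(\gr N)|_{S_\fs}$. Since
$M_K$ is an affine space, $H^*(\fm_\fk,\CC[M_K])=\CC$. Therefore $E_3$ is
$(\gr N)|_{S_\fs}$, in total degree $d$.

For convergence, put $Q'=U/\fm_\xi U$. Its Kazhdan filtration is bounded
below. The automorphism $a\mapsto a-\xi(a)$ of $U(\fm)$ preserves the
Kazhdan filtration. Together with the Poincar\'e--Birkhoff--Witt theorem,
this shows that $C(U)$ is a filtered free resolution of $Q'$, placed in
degree $\dim\fm$, up to a shift of filtration. In particular,
$Q'=\Ext_\fg^{\dim\fm}(Q,U)$ is a filtered $(\cW,U)$-bimodule, and $\gr\cW$
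acts on $\gr Q'=\CC[e+\fm^\perp]$ by multiplication.

Choose a finite resolution $F_\bullet\to N$ by free $U$-modules of finite
rank that is graded by $h$-weights and strict for the usual filtrations. It
is then strict for the Kazhdan filtrations. We obtain filtered
quasi-isomorphisms
\[
 C(N)\longleftarrow\operatorname{Tot}C(F_\bullet)\longrightarrow
 Q'\otimes_UF_\bullet[-\dim\fm].
\]
The last complex consists of filtered $\cW$-modules, and its filtration is
exhaustive and bounded below. Its spectral sequence converges and agrees
from $E_1$ onward with the one computed above. This proves the vanishing
and the formula for the associated graded module. Finite generation
follows.

The action $u\cdot v=u^2\Ad(u^{-h})v$ of $\CC^\times$ contracts $S_\fs$ to
$e$ and preserves the closed set $\operatorname{Supp}(\gr N)$. This set
therefore meets $S_\fs$ exactly when it contains $e$.
\end{proof}

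\subsection{Averaging}

Let $\cD=\cD(G)$ be the ring of differential operators on $G$. Embed $U$ in
$\cD$ by differentiating the left regular representation. Then
$\cD=\CC[G]\otimes U$ is free as a right $U$-module. Left translation
defines an action of $G$ on $\cD$, denoted by $\Ad$, which extends the
adjoint action on $U$.

Let $R$ be $U$ or $\cD$, and let $N$ be an $R$-module. Regard
$\CC[M]\otimes N$ as the space of regular functions $F\colon M\to N$. For
$a\in\fm$, $r\in R$ and $u\in M$, put
\[
 (aF)(u)=(a-\xi(a))F(u)-\tfrac{d}{ds}\big|_{s=0}F(\exp(sa)u),
 \qquad
 (rF)(u)=\Ad(u)(r)F(u).
\]
These actions commute. Following Duflo--Vergne \cite{DV87}, let $\Av(N)$ be
the cochain complex of $\fm$ with coefficients in $\CC[M]\otimes N$. It is
a complex of $R$-modules.

\begin{lemma}\label{lem:averaging}
Let $N$ be a $U$-module.
\begin{enumerate}
\item $H^i\Av(N)\simeq Q\otimes_\cW H^i(\fm,N\otimes\CC_{-\xi})$ as
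$U$-modules.
\item $\Av(\cD\otimes_UN)\simeq\cD\otimes_U\Av(N)$ as complexes of
$\cD$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluation at $1$ identifies $H^0\Av(N)$ with the submodule $\Gamma_\xi N$
on which $\fm_\xi$ acts locally nilpotently. If $N$ is injective over $U$,
it is injective over $U(\fm)$. Then $\CC[M]\otimes N$ is $\fm$-acyclic,
because $\CC[M]$ is a union of finite-dimensional $\fm$-modules. Hence
$H^i\Av=R^i\Gamma_\xi$. By Skryabin's theorem, $\Hom_\fg(Q,\cdot)$ is exact
on locally nilpotent modules. Thus
$\Hom_\fg(Q,R^i\Gamma_\xi N)=\Ext^i_\fg(Q,N)$, which proves (i).

For (ii), send $r\otimes F\in\cD\otimes_U(\CC[M]\otimes N)$ to the function
$u\mapsto\Ad(u)(r)\otimes F(u)$. This map is well defined and commutes with
the actions of $\cD$ and $\fm$. After writing $\cD=\CC[G]\otimes U$, it is
induced by the automorphism $(u,g)\mapsto(u,u^{-1}g)$ of $M\times G$. It is
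therefore bijective.
\end{proof}

\section{Proof of semisimplicity}

We use two results on algebraic $\cD$-modules. All functors between
categories of $\cD$-modules in this section are derived.

\begin{proposition}\label{prop:inputs}
Let $X_1$ and $X_2$ be smooth separated complex varieties, and put
$n=\dim X_1$.
\begin{enumerate}
\item Let $\cQ$ be a holonomic complex on $X_1\times X_2$. Suppose that the
functor $\cM\mapsto\pr_{2*}(\pr_1^!\cM\otimes^!\cQ)$ preserves bounded
complexes with coherent cohomology. Then, for holonomic $\cM$, the
composite of the natural maps
\[
 \pr_{2!}(\pr_1^*\cM\otimes^*\cQ)[-2n]\longrightarrow
 \pr_{2!}(\pr_1^!\cM\otimes^!\cQ)\longrightarrow
 \pr_{2*}(\pr_1^!\cM\otimes^!\cQ)
\]
is an isomorphism.
\item The direct image of a semisimple holonomic module under a projective
morphism $X_1\to X_2$ has semisimple cohomology modules.
\end{enumerate}
\end{proposition}

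Part (i) is due to Gaitsgory \cite[Sections~1--2]{Gai16}. Part (ii) is
Mochizuki's decomposition theorem \cite[Chapter~19]{Moc11}, which allows
irregular singularities.

\begin{proposition}\label{prop:semisimple-D}
Let $\cM$ be a simple holonomic $\cD$-module on $K\backslash G$, and let
$N$ be the module of global sections of its pullback to $G$. Then each
$H^i\Av(N)$ is a finite direct sum of simple $\cD$-modules.
\end{proposition}

\begin{proof}
Put $X_1=K\backslash G$ and $Y=(M_K\backslash M)\times G$. Define
\[
 p_1\colon Y\to X_1,\quad(M_Ku,g)\mapsto Kug,
 \qquad
 p_2\colon Y\to G,\quad(M_Ku,g)\mapsto g.
\]
The variety $X_1$ is affine, and orbits of unipotent groups on affine
varieties are closed. Hence $M_K\backslash M\to X_1$ is a closed immersion,
and so is $(p_1,p_2)\colon Y\to X_1\times G$. The character $\xi$
integrates to a homomorphism $M\to\mathbb G_a$ that is trivial on $M_K$.
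It therefore defines a regular function on $Y$. Let $\mathcal E$ be the
associated exponential connection of rank one. Put
$\cQ=(p_1,p_2)_*\mathcal E$. Up to a shift, the functor with kernel $\cQ$
is
\[
 \Phi(\cM')=p_{2*}(p_1^!\cM'\otimes\mathcal E).
\]

Let $\cM'$ be any $\cD$-module on $X_1$, and let $N'$ be the module of
sections of its pullback to $G$. By definition, $\Av(N')$ is a relative de
Rham complex along $M\times G\to G$. Its coefficient module is the pullback
of $N'$ under multiplication, twisted by the exponential connection. This
module is pulled back from $Y$, and the fibers of $M\times G\to Y$ are
affine spaces. Consequently,
\begin{equation}\label{eq:geometric-average}
 \Av(N')\simeq\Gamma(G,\Phi(\cM'))\quad\text{up to a shift}.
\end{equation}

We check that $\Phi$ preserves coherence. Since $X_1$ is smooth and affine,
it suffices to treat $\cM'=\cD_{X_1}$. In that case
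$N'=\cD/\cD\fk=\cD\otimes_UN_0$, where $N_0=U/U\fk$. By
Lemma~\ref{lem:averaging},
\[
 H^i\Av(N')\simeq
 \cD\otimes_UQ\otimes_\cW H^i(\fm,N_0\otimes\CC_{-\xi}).
\]
The last factor is finitely generated over $\cW$ by
Lemma~\ref{lem:filtration}. Hence $H^i\Av(N')$ is finitely generated over
$\cD$, as required.

Now let $\cF$ be the shift of $p_1^!\cM\otimes\mathcal E$ that lies in
degree zero. It is simple and holonomic, because $p_1$ is smooth and
surjective with connected fibers. Since $(p_1,p_2)$ is a closed immersion,
Proposition~\ref{prop:inputs}(i) shows that the natural map
$p_{2!}\cF\to p_{2*}\cF$ has a right inverse.

Choose a smooth projective compactification of $M_K\backslash M$. It gives
a factorization $p_2=\bar p\circ j$, where $j$ is an open immersion and
$\bar p$ is projective. The natural map factors as
\[
 p_{2!}\cF=\bar p_*j_!\cF\longrightarrow\bar p_*j_{!*}\cF
 \longrightarrow\bar p_*j_*\cF=p_{2*}\cF .
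\]
Thus $p_{2*}\cF$ is a direct summand of $\bar p_*j_{!*}\cF$. The module
$j_{!*}\cF$ is simple and holonomic, so
Proposition~\ref{prop:inputs}(ii) and \eqref{eq:geometric-average} finish
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
The vanishing and nonvanishing assertions are contained in
Lemma~\ref{lem:filtration}.

Let $B_0\subset G$ be a Borel subgroup. By Beilinson--Bernstein
localization \cite{BB81}, $V$ is the space of global sections of a simple
$K$-equivariant twisted $\cD$-module on $G/B_0$, with dominant twist. This
module is holonomic because $K$ has finitely many orbits. For a dominant
twist, the global sections functor is exact and takes each simple module to
a simple $\fg$-module or to zero.

Pullback to $G$ identifies the twisted $\cD$-modules on $G/B_0$ with a full
subcategory $\mathcal C$ of $\cD$-modules. Its objects are those on which
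the action of $\operatorname{Lie}B_0$ by right translations, shifted by a
fixed character, integrates to $B_0$. The subcategory $\mathcal C$ is closed
under subquotients, and global sections correspond to $B_0$-invariants.
Hence $V=N^{B_0}$ for a simple holonomic module $N\in\mathcal C$. By
$K$-equivariance, $N$ is the pullback of a simple holonomic module on
$K\backslash G$.

Left and right translations commute. Thus $\Av(N)$ is a complex in
$\mathcal C$, and $\Av(N)^{B_0}=\Av(V)$. Exactness of invariants on
$\mathcal C$ and Lemma~\ref{lem:averaging}(i) give
\[
 \bigl(H^d\Av(N)\bigr)^{B_0}\simeq H^d\Av(V)\simeq Q\otimes_\cW\Wh_e(V).
\]
By Proposition~\ref{prop:semisimple-D}, $H^d\Av(N)$ is a finite direct sum
of simple objects of $\mathcal C$. The left side is therefore a finite
direct sum of simple $\fg$-modules. By Skryabin's equivalence, $\Wh_e(V)$
is a finite direct sum of simple $\cW$-modules.
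\end{proof}

\end{document}
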